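\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Que}[Thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Cup products on configuration spaces]{Cup products on configuration spaces distinguish homotopy equivalent manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the homotopy type of a closed manifold does not determine the cohomology rings of its configuration spaces. For every $n\ge4$, the spaces of $n$ ordered points in the lens spaces $L_{7,1}$ and $L_{7,2}$ have non-isomorphic cohomology rings, both integrally and modulo $7$. Similar pairs exist in every odd dimension greater than one.
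\end{abstract}

\maketitle

\section{Introduction}

Let $F_n(M)$ be the space of ordered configurations of $n$ distinct points in a closed smooth manifold $M$. Longoni and Salvatore \cite{LS} discovered that its homotopy type is not determined by that of $M$. The invariant they used is a secondary operation on a covering space. The classical invariants of $F_n(M)$ behave better. Its homotopy groups depend only on the homotopy type of $M$ by work of Levitt \cite{Le}, and so do its cohomology groups and Steenrod operations by work of Aouina and Klein \cite{AK}. This leaves the following question, which to our knowledge has remained open.

\begin{Que}
Does the homotopy type of a closed manifold $M$ determine the graded ring $H^*(F_n(M))$?
\end{Que}

The known cases suggest a positive answer. If $M$ is oriented, then $H^*(F_2(M))$ is the cokernel of the Gysin map of the diagonal, which is a homotopy invariant. The answer is positive over the rationals for smooth complex projective varieties \cite{K,T}, and over the reals for simply connected manifolds \cite{CW,I}. It is positive with any coefficients if $M$ is $n$-connected \cite{HI}. Even the universal coverings compared in \cite{LS} have isomorphic cohomology rings, and the later work on lens spaces in \cite{Mi,ES} also relies on secondary invariants. A hint in the other direction comes from string topology: Naef \cite{N} showed, again with lens spaces, that the string coproduct is not homotopy invariant.

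We prove that the answer is negative. The lens spaces $L_{7,1}$ and $L_{7,2}$ are homotopy equivalent, but for all $n\ge4$ the spaces $F_n(L_{7,1})$ and $F_n(L_{7,2})$ have non-isomorphic cohomology rings over $\Z$ and over $\mathbb F_7$. More generally, consider a lens space with weights $r_1,\dots,r_m$ and fundamental group of prime order $p\ge7$, where $p\nmid m$. We show that the integral ring and the mod $p$ ring each determine whether $(r_1^{-2}+\dots+r_m^{-2})/m$ is a square modulo $p$.

The idea we take from \cite{LS} is to move the diagonal by a linear isotopy, to view its track as a cohomology class, and to multiply such classes by intersecting the tracks along the core circles. In \cite{LS} this gives a Massey product on the universal covering of $F_2$. We let two points travel along the track, which gives a class on $F_3$ itself, and we find that the weights appear in an ordinary cup product on $F_4$. Circle actions of the same kind are used in \cite{N}, and relative cycles of ordered points on a loop occur in \cite{Mo}.

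After fixing notation we compute these products. We then show that they are nontrivial and that no ring isomorphism can hide the weights. Finally we pass to more points and give examples in all odd dimensions.

\section{Lens spaces and their diagonals}

Fix a prime $p\ge7$ and an integer $m\ge2$ not divisible by $p$. Put $d=2m-1$ and $\zeta^t=e^{2\pi it/p}$. Given integers $r_1,\dots,r_m$ prime to $p$, the lens space $L=L(p;r_1,\dots,r_m)$ is the quotient of $S^d\subset\C^m$ by the group $G$ generated by $\operatorname{diag}(\zeta^{r_1},\dots,\zeta^{r_m})$. In particular $L_{p,q}=L(p;1,q)$.

\begin{Def}
Put $\lambda=r_1^{-2}+\dots+r_m^{-2}\in\Fp$. We call $L$ \emph{split} if $\lambda/m$ is a square in $\Fp$, possibly zero.
\end{Def}

Changing the generator of $G$ multiplies $\lambda$ by a nonzero square. So we may and do assume that the $r_j$ are distinct positive integers and that $r_1=1$.

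Let $K_j\subset L$ be the image of the $j$th coordinate circle, with its usual orientation. Its normal bundle is complex, and the orientation of $L$ is that of $K_j$ followed by the complex one. The circle $K=K_1$ generates $\pi_1(L)$. Let $u\in H^{d-1}(L;\Z)$ be its dual class and let $v$ generate $H^2(L;\Z)$. Then $u=\kappa v^{m-1}$ for a unit $\kappa\in\Fp$.

Coefficients are in $\Fp$ unless indicated, and integral classes keep their names after reduction. We have
\[
H^*(L)=\Lambda(x)\otimes\Fp[v]/(v^m),
\]
where $x$ has degree one and Bockstein $v$. We write $x_i,v_i,u_i$ for the classes on $L^n$ or $F_n=F_n(L)$ pulled back from the $i$th factor. All degrees are cohomological. Set
\begin{gather*}
P=\Fp[v_1,\dots,v_4]/(v_1^m,\dots,v_4^m),\qquad U=u_1u_2u_3u_4,\\
\delta_{ij}=\kappa\sum_{a+b=m-1}v_i^av_j^b,\qquad w_{ijk}=\delta_{ij}\delta_{ik}.
\end{gather*}
The algebra $P$ satisfies Poincar\'e duality, with top class $U$ of degree $4d-4$.

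\begin{Lem}\label{alg}
Let $\{i,j,k,l\}=\{1,2,3,4\}$.
\begin{enumerate}
\item Multiplication by $\delta_{ij}$ maps $P/(v_i-v_j)$ isomorphically onto the annihilator of $v_i-v_j$. The same holds for any number of variables.
\item The element $w_{ijk}$ is symmetric in its indices. It spans the common annihilator of $v_i-v_j$ and $v_i-v_k$ in degree $2d-2$.
\item We have $w_{ijk}u_iu_l=U$, $w_{ijk}w_{ijl}=mU$ and $w_{ijk}^2=0$. The four elements $w_{ijk}$ are linearly independent.
\end{enumerate}
\end{Lem}

\begin{proof}
It is enough to prove (1) for two variables. The cokernel of $v_i-v_j$ then has dimension $m$, hence so does the kernel. The elements $v_i^a\delta_{ij}$, $0\le a<m$, lie in the kernel and are nonzero of distinct degrees. Applying (1) twice gives (2).

The products in (3) follow from $\delta_{ij}u_i=u_iu_j$, from $u_i^2=0$, and from $\delta_{ij}\equiv mu_i$ modulo $v_i-v_j$. Multiplying a linear relation among the $w$'s by $u_ku_l$ shows that $w_{ijk}$ and $w_{ijl}$ have opposite coefficients. This holds for every pair and $p$ is odd, so all coefficients vanish.
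\end{proof}

The diagonal class in $H^d(L^2)$ is nonzero and is killed by $v_1-v_2$ and $x_1-x_2$. Hence it is a nonzero multiple of $(x_1-x_2)\delta_{12}$.

Let $D\subset L^n$ be the union of the diagonals $y_i=y_j$, and let $W$ be the set of points lying on at most one of them. Let $\mathcal M$ be a local system on $L^n$. The complement of $W$ has codimension $2d$, so $H^e(L^n;\mathcal M)\to H^e(W;\mathcal M)$ is bijective for $e\le 2d-2$ and injective for $e=2d-1$. Moreover $W\setminus F_n$ is a disjoint union of closed submanifolds $F^{ij}\cong F_{n-1}$ of codimension $d$. We obtain a long exact sequence, natural in $\mathcal M$,
\begin{equation}\label{gysin}
H^e(W;\mathcal M)\to H^e(F_n;\mathcal M)\xrightarrow{\mathrm{res}}
\bigoplus_{i<j}H^{e-d+1}(F^{ij};\mathcal M)\to H^{e+1}(W;\mathcal M).
\end{equation}
On classes restricted from $L^n$, the last map is multiplication by the diagonal classes.

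\begin{Prop}\label{low}
The map $H^e(L^n)\to H^e(F_n)$ is bijective for $e\le d-1$. The classes $v_1,\dots,v_n$ form a basis of $H^2(F_n)/H^1(F_n)^2$, and also of the torsion subgroup of $H^2(F_n;\Z)$.
\end{Prop}

\begin{proof}
The $F^{ij}$ are connected and the classes $(x_i-x_j)\delta_{ij}$ are linearly independent. So the mod $p$ statements follow from \eqref{gysin}. The integral one holds because $F_n\to L^n$ is an isomorphism on fundamental groups, $D$ having codimension at least three.
\end{proof}

\section{Cup products}

We use the duality $H^e(F_n)\cong H_{nd-e}(L^n,D)$. A proper cooriented smooth map to $F_n$ defines a cohomology class. The product of the classes of two transverse maps is the class of their fiber product (see \cite[\S1]{Q}).

The six components of $F_4(K_j)$ correspond to the cyclic orders on $\{1,2,3,4\}$. They are closed submanifolds of $F_4$, cooriented by their complex normal bundles. So a function $h$ on the set of cyclic orders defines a class $[K_j,h]\in H^{4d-4}(F_4)$. We abbreviate $[K,h]$ to $[h]$; thus $[1]=U$. Let $\eps_{ijk}$ be the function equal to $1$ if $i,j,k$ occur in this cyclic order, and to $-1$ otherwise.

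The torus $(S^1)^m/G$ acts on $L$, and
\[
\gamma(t)=(\zeta^{r_1t},\dots,\zeta^{r_mt})
\]
is a homomorphism from $\R/\Z$ to this torus. Let $\Sigma=\{(s,t)\mid 0\le s\le t\le1\}$ and consider the track
\[
\mathcal H\colon L\times\Sigma\to L^3,\qquad
\mathcal H(y,s,t)=(y,\gamma(s)y,\gamma(t)y).
\]
It maps the boundary into $D$, so it defines a class $A\in H^{2d-2}(F_3;\Z)$, represented by the proper map $\mathcal H^{-1}(F_3)\to F_3$.

Suppose that $y\in K_j$. The derivative of $\mathcal H$ is then the direct sum of an orientation preserving isomorphism $T(K_j\times\Sigma)\to T(K_j^3)$ and of the complex linear map
\begin{equation}\label{normal}
\xi\mapsto(\xi,\gamma(s)\xi,\gamma(t)\xi)
\end{equation}
of normal spaces. At such points the coorientation of $\mathcal H$ is therefore the complex one, up to a sign which depends only on $d$ and on conventions. We fix the sign of $A$ so that it is the complex one.

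The map $(y,s,t)\mapsto(\gamma(s)y,t-s,1-s)$ covers a cyclic permutation of the factors of $L^3$. Both maps have order three and thus preserve orientations, so $A$ is cyclically invariant. Let $A_{ijk}$ be the pullback of $A$ along $(y_i,y_j,y_k)\colon F_4\to F_3$. Then
\[
a_{ijk}=A_{ijk}-A_{ikj}\in H^{2d-2}(F_4;\Z)
\]
is alternating in its indices.

\begin{Prop}\label{prod}
For $\{i,j,k,l\}=\{1,2,3,4\}$ the following hold in $H^*(F_4)$:
\begin{gather}
v_ia_{ijk}=v_ja_{ijk}=v_ka_{ijk},\qquad a_{ijk}^2=0,\label{p1}\\
a_{ijk}u_iu_l=[\eps_{ijk}],\label{p2}\\
a_{ijk}a_{ijl}=m\left[\eps_{ijk}\eps_{ijl}-\tfrac13\right]+\tfrac{\lambda}{3}\,U.\label{p3}
\end{gather}
\end{Prop}

\begin{proof}
By symmetry we take $(i,j,k,l)=(1,2,3,4)$. The three components of $\mathcal H$ are homotopic maps to $L$, which gives the first part of \eqref{p1}. The class $a_{123}^2$ comes from $H^{4d-4}(F_3)\cong H_{4-d}(L^3,D)$. This group vanishes for $d\ge5$. It also vanishes for $d=3$, since $D$ is connected and contains $L\vee L\vee L$.

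The map $\mathcal H$ is transverse to $K\times L^2$, with preimage $K\times\Sigma$. As $r_1=1$, the interior of this preimage is mapped diffeomorphically onto the component $\eps_{123}=1$ of $F_3(K)$. So $a_{123}u_1$ is pulled back from the class of $F_3(K)$ with multiplicity $\eps_{123}$. Taking the external product with $u$ and restricting to $F_4\subset F_3\times L$ gives \eqref{p2}.

For \eqref{p3} we perturb one of the two tracks. Put
\[
\varphi(t)=\frac{t(1-t)}{2\max_jr_j},\qquad
\gamma'(t)=(\zeta^{r_1t+\varphi(t)},\dots,\zeta^{r_mt+\varphi(t)}),\qquad 0\le t\le1.
\]
The loop $\gamma'$ is homotopic to $\gamma$ with fixed ends, so its track also represents $A$. Like $\gamma$, it moves each point of $K_j$ exactly $r_j$ times around $K_j$ with positive speed. The description of the derivative and of the coorientation therefore applies to it as well.

\begin{Lem}\label{meet}
If $\gamma(s)y=\gamma'(t)y$ with $0<t<1$, then $y\in K_j$ for some $j$, and $\gamma(s)^{-1}\gamma'(t)$ fixes no nonzero vector normal to $K_j$ at $y$.
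\end{Lem}

\begin{proof}
Lift $y$ to $z\in S^d$. For some $\tau\in t-s+\Z$, the diagonal matrix with entries $\zeta^{r_i\tau+\varphi(t)}$ fixes $z$. If its entries in two places $i\ne j$ were equal to $1$, eliminating $\tau$ would give $(r_j-r_i)\varphi(t)\in p\Z$. But $0<|r_j-r_i|\varphi(t)<1$. So exactly one entry is $1$, and $z$ lies on the corresponding axis. The other entries are the eigenvalues on the normal space.
\end{proof}

\begin{Lem}\label{inter}
We have $a_{123}a_{124}=\sum_j r_j^2\,[K_j,\eps_{123}\eps_{124}]$.
\end{Lem}

\begin{proof}
Represent $A_{123},A_{132}$ by means of $\gamma$, and $A_{124},A_{142}$ by means of $\gamma'$. At an intersection point of one of the former with one of the latter we have $y_2=\gamma(s)y_1=\gamma'(t)y_1$ for some $s,t\in(0,1)$. By Lemma~\ref{meet}, $y_1$ lies on some $K_j$, and then so do all four points.

There the images of both derivatives contain $T(K_j^4)$. By \eqref{normal} their normal parts are complex subspaces of the form
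\[
\{(\xi,\gamma(s)\xi,\gamma(s')\xi,\xi_4)\}\quad\text{and}\quad
\{(\xi,\gamma'(t)\xi,\xi_3,\gamma'(t')\xi)\},
\]
with $\xi,\xi_3,\xi_4$ arbitrary. They are complementary by Lemma~\ref{meet}. So the intersection is transverse and carries the complex coorientation.

It remains to count sheets over a point of $F_4(K_j)$. Each of the $r=r_j$ laps of $y_1$ around $K_j$ passes once through $y_2$ and once through $y_3$. Hence $A_{123}$ has $(r^2+r\eps_{123})/2$ sheets and $A_{132}$ has $(r^2-r\eps_{123})/2$. The difference is $r\eps_{123}$. In the same way $a_{124}$ contributes $r\eps_{124}$, and the numbers of sheets multiply in a fiber product.
\end{proof}

\begin{Lem}\label{cover}
Let $\eta=\eps_{123}\eps_{124}-\frac13$. Then $[\eta]=r_j^2[K_j,\eta]$ and $[1]=r_j^4[K_j,1]$.
\end{Lem}

\begin{proof}
The loops $t\mapsto\gamma(t)y$, $y\in L$, are freely homotopic to one another. So $K$ is homotopic to the $r$-fold covering $\pi\colon\R/r\Z\to\R/\Z=K_j$, where $r=r_j$. Homotopic loops induce homotopic maps of pairs $((S^1)^4,D)\to(L^4,D)$. Therefore $[h]=[K_j,\pi_*h]$, where $\pi_*h$ is the sum of $h$ over the lifts of a configuration. Clearly $\pi_*1=r^4$.

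Let $y_1=0$ and $y_2,y_3,y_4\in(0,1)$. At the cost of a factor $r$ we may lift $y_1$ to $0$. If $y_2$ is lifted to $y_2+b$ with $0\le b<r$, the sum of $\eps_{123}$ over the lifts of $y_3$ is $\eps_{123}(y)+r-1-2b$, and likewise for $y_4$. The numbers $r-1-2b$ have sum $0$, and their squares have sum $r(r^2-1)/3$. Hence
\[
\pi_*(\eps_{123}\eps_{124})=r^2\eps_{123}\eps_{124}+\tfrac13r^2(r^2-1),
\]
which says that $\pi_*\eta=r^2\eta$.
\end{proof}

By Lemma~\ref{cover} the $j$th term in Lemma~\ref{inter} is $[\eta]+\frac13r_j^{-2}U$. Summing over $j$ proves \eqref{p3}.
\end{proof}

\section{Nontriviality of the products}

The ring $H^*(F_4)$ contains classes whose products we have not computed. We now define an ideal which disposes of them but retains the classes $[h]$.

Let $I$ be the augmentation ideal of $\Fp[G^4]=\Fp[t_1,\dots,t_4]/(t_1^p,\dots,t_4^p)$, where $1+t_i$ generates the $i$th copy of $G$. Let $\mathcal N_e=\Fp[G^4]/I^{e+1}$, and let $\mathcal M_e$ be its dual. These are local systems on $L^4$, with $\Fp=\mathcal M_0\subset\mathcal M_1\subset\mathcal M_2$. Define the ideal
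\[
J=\ker\bigl(H^*(F_4)\to H^*(F_4;\mathcal M_2)\bigr).
\]
The quotient $\mathcal M_1/\mathcal M_0$ is the constant system of vectors $(z_i)$, and $\mathcal M_2/\mathcal M_1$ is the constant system of symmetric matrices $(z_{ij})$. Up to units, the connecting homomorphisms of the extensions $\mathcal M_1$ and $\mathcal M_2/\mathcal M_0$ are
\begin{equation}\label{conn}
(z_i)\mapsto\sum_ix_iz_i,\qquad (z_{ij})\mapsto\Bigl(\sum_jx_jz_{ij}\Bigr)_i .
\end{equation}
In particular, on any subspace of $L^4$, multiples of the $x_i$ vanish with coefficients in $\mathcal M_1$. Thus $x_i\in J$.

The next proof uses the complex of Bendersky and Gitler \cite{BG}, together with the familiar device of killing obstructions by comparing eigenvalues of a self-map.

\begin{Prop}\label{indep}
If $[h]\in J$, then $h=0$. Moreover $P\to H^*(F_4)/J$ is injective.
\end{Prop}

\begin{proof}
The second statement follows from the first, as every nonzero ideal of $P$ contains $U=[1]$. For the first we show that the map
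\begin{equation}\label{onto}
H^4(L^4,D;\mathcal N_2)\to H^4(K^4,D\cap K^4;\Fp),
\end{equation}
given by restriction and augmentation, is onto. This is enough. Indeed $h$ is an element of $H_4(K^4,D\cap K^4)$, and $[h]\in J$ means that its image in $H_4(L^4,D;\mathcal M_2)$ is zero. Then $h$ pairs trivially with the image of \eqref{onto}.

Let $X$ be $L$ or $K$. For a set $S$ of edges of the complete graph on $\{1,2,3,4\}$, let $X_S\subset X^4$ be given by $y_i=y_j$ for $ij\in S$. The cohomology of $X^4$ relative to its diagonals, with coefficients in a local system $\mathcal N$, is computed by the Mayer--Vietoris complex
\[
C(X;\mathcal N)=\bigoplus_S C^{*-|S|}(X_S;\mathcal N).
\]
Let $C_j$ be the subcomplex given by the graphs $S$ with at most $j$ components, so that $C_0=0$ and $C_4=C$. The complex of connected graphs on $b$ labelled vertices, with differential adding an edge, has cohomology only in the degree of $b-1$ edges \cite{V}. Hence $H^e(C_j/C_{j-1})$ is, naturally, a direct sum of copies of $H^{e-4+j}(X^j)$ when $\mathcal N=\Fp$.

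Let $c>0$ be a primitive root modulo $p$. Raising all coordinates to the power $c$ and normalizing defines a based map $f\colon L\to L$ which is the $c$th power map on $G$. So $f^*x=cx$ and $f^*v=cv$. The map $f^4$ preserves each $L_S$. Combined with the automorphism $g\mapsto g^{1/c}$ of $G^4$, it acts on the complexes $C_j(L;\mathcal N_e)$, compatibly with the maps between them. The action on the constant system $I^e/I^{e+1}$ is multiplication by $c^{-e}$.

A monomial in $H^{j+1}(L^j)$ has between $1$ and $j$ factors $x_i$ or $v_i$, since it must contain some $v_i$. It follows that
\begin{equation}\label{eig}
\text{the eigenvalues on $H^5(C_j(L;\Fp))$ are among $c,c^2,\dots,c^j$.}
\end{equation}

We prove by induction on $j$ that $H^4(C_j(L;\mathcal N_2))\to H^4(C_j(K;\Fp))$ is onto. For $X=K$ the group $H^4(C_j/C_{j-1})$ is spanned by copies of $x_1\cdots x_j$. So it suffices to lift each corresponding class for $X=L$ to $H^4(C_j(L;\mathcal N_2))$. Such a class has eigenvalue $c^j$. By \eqref{eig} its coboundary in $H^5(C_{j-1}(L;\Fp))$ vanishes, so it lifts to $H^4(C_j(L;\Fp))$.

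We now lift the coefficients to $\mathcal N_1$ and then to $\mathcal N_2$, choosing every lift in the generalized eigenspace of $c^j$. The obstructions lie in
\[
H^5(C_j(L;\Fp))\otimes I^e/I^{e+1},\qquad e=1,2.
\]
The eigenvalues there are of the form $c^{w-e}$ with $1\le w\le j$. None equals $c^j$, because $1\le j-w+e\le5<p-1$. So the obstructions vanish. The case $j=4$ is the surjectivity of \eqref{onto}.
\end{proof}

\begin{Prop}\label{span}
The group $H^{2d-2}(F_4)$ is spanned by the classes $a_{ijk}$ and by elements of $P$ and $J$.
\end{Prop}

\begin{proof}
The classes $a_{123},a_{124},a_{134},a_{234}$ are independent modulo $P+J$. To see this, multiply a relation with coefficients $c_{ijk}$ by $u_1u_4$. By \eqref{p1}, \eqref{p2} and Proposition~\ref{indep}, the function $c_{123}\eps_{123}+c_{234}\eps_{234}$ is constant, so $c_{123}=c_{234}=0$. The other coefficients vanish by symmetry. It remains to show that $P+J$ has codimension at most four in this degree.

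Let $z\in H^{2d-2}(F_4)$. By Proposition~\ref{low} its residues in \eqref{gysin} belong to copies of $H^{d-1}(L^3)$. Let $\ell_{ij}\in P/(v_i-v_j)$ be the part of the residue along $F^{ij}$ which involves no $x$. The last map of \eqref{gysin} kills $\operatorname{res}z$, which gives an equation in $H^{2d-1}(L^4)$. Its part linear in the $x_i$ reads
\begin{equation}\label{flow}
\sum_{j\ne i}g_{ij}=0\quad\text{for all }i,\qquad\text{where } g_{ij}=-g_{ji}=\pm\delta_{ij}\ell_{ij}.
\end{equation}

We claim that the solutions $(g_{ij})$ form a space of dimension at most four. Multiply the equation for $i=4$ by $(v_4-v_1)(v_4-v_2)$. By Lemma~\ref{alg} this product kills $\ell=\ell_{34}$ in $P/(v_3-v_4)$. Hence $(v_4-v_2)\ell=\delta_{14}\theta$ for a linear form $\theta$ in $v_1,v_2,v_4$. Setting $v_2=v_4$ shows that $\theta=\alpha(v_4-v_2)+\alpha'(v_4-v_1)$ for some scalars $\alpha,\alpha'$. Then $v_4-v_2$ kills $\ell-\alpha\delta_{14}$, which is therefore a scalar multiple of $\delta_{24}$. So $g_{34}$ is a combination of $w_{134}$ and $w_{234}$. By symmetry each $g_{ij}$ is a combination of $w_{ijk}$ and $w_{ijl}$. As the $w$'s are independent, \eqref{flow} forces the coefficients of $w_{ijk}$ in $g_{ij},g_{jk},g_{ki}$ to agree. This leaves four parameters, as claimed.

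Finally suppose that all $g_{ij}$, and thus all $\ell_{ij}$, vanish. We must show that $z\in P+J$. The residues of $z$ lie in the ideal generated by the $x_i$, so they vanish with coefficients in $\mathcal M_1$. By \eqref{gysin}, the image of $z$ in $H^{2d-2}(F_4;\mathcal M_1)$ is the restriction of a class $y\in H^{2d-2}(L^4;\mathcal M_1)$. The image $(y_i)$ of $y$ with coefficients in $\mathcal M_1/\mathcal M_0$ satisfies $\sum x_iy_i=0$, by \eqref{conn}.

Now $H^*(L^4)$ is free over $\Lambda(x_1,\dots,x_4)$, where the relations among the $x_i$ are generated by $x_ix_j+x_jx_i=0$. So $y_i=\sum_jx_jy_{ij}$ for a symmetric matrix $(y_{ij})$. By \eqref{conn} we can change $y$ by an element of the kernel of $H^*(L^4;\mathcal M_1)\to H^*(L^4;\mathcal M_2)$ so that it comes from $H^*(L^4)$. Hence $z$ is congruent modulo $J$ to a class restricted from $H^*(L^4)$. Such classes lie in $P+J$, since $x_i\in J$.
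\end{proof}

\section{Non-isomorphic rings for four points}

Let $L'$ be a second lens space with the same $p$ and $m$. We mark the objects attached to it by a prime. Our main result is the following.

\begin{Thm}\label{main}
Let $R$ be $\Z$ or $\Fp$, and suppose that $H^*(F_4(L);R)$ and $H^*(F_4(L');R)$ are isomorphic graded rings. Then $L$ is split if and only if $L'$ is split. In particular $F_4(L_{7,1})$ and $F_4(L_{7,2})$ have non-isomorphic cohomology rings over $\Z$ and over $\mathbb F_7$.
\end{Thm}

\begin{proof}
The last assertion follows from the first, since $\lambda/m$ equals $1$ for $L_{7,1}$ and $5$ for $L_{7,2}$, and $5$ is not a square modulo $7$.

By symmetry we may assume that $\lambda'=m\tau^2$ with $\tau\in\Fp$, and we must show that $L$ is split. Write a function on the cyclic orders as $h=h_0+h_1+h_2$, where $h_0$ is constant, $h_1$ is odd under reversal of the order, and $h_2$ is even with mean zero. Thus $\eps_{ijk}$ is of the second kind and $\eps_{ijk}\eps_{ijl}-\frac13$ is of the third. Fix a cyclic order $\sigma$. By Proposition~\ref{indep} there is a linear form $\langle\;\rangle$ on $H^{4d-4}(F_4(L'))$ which vanishes on $J'$ and satisfies
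\[
\langle[h]'\rangle=h_0+\tau h_1(\sigma)+\tau^2h_2(\sigma).
\]
Since $\langle U'\rangle=1$, it induces the duality pairing on $P'$. So for each $z\in H^{2d-2}(F_4(L'))$ there is a unique $\bar z\in P'$ of the same degree such that $\langle\bar zq\rangle=\langle zq\rangle$ for all $q\in P'$ of degree $2d-2$.

\begin{Lem}\label{mult}
We have $\langle yz\rangle=\langle\bar y\bar z\rangle$ for all $y,z\in H^{2d-2}(F_4(L'))$.
\end{Lem}

\begin{proof}
This is clear if $y$ or $z$ lies in $P'$ or $J'$. By Proposition~\ref{span} only the classes $a'_{ijk}$ remain. Modulo $v'_i-v'_j$ and $v'_i-v'_k$, every $q\in P'$ of degree $2d-2$ is a multiple of $u'_iu'_l$. So \eqref{p1}, \eqref{p2} and Lemma~\ref{alg} give
\[
\overline{a'_{ijk}}=\tau\eps_{ijk}(\sigma)\,w'_{ijk}.
\]
For $y=z=a'_{ijk}$ both sides of the assertion are zero. For $y=a'_{ijk}$ and $z=a'_{ijl}$, formula \eqref{p3} yields
\[
\langle yz\rangle=m\tau^2\left(\eps_{ijk}(\sigma)\eps_{ijl}(\sigma)-\tfrac13\right)+\tfrac{\lambda'}3
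=m\tau^2\eps_{ijk}(\sigma)\eps_{ijl}(\sigma).
\]
This is $\langle\bar y\bar z\rangle$ by Lemma~\ref{alg}.
\end{proof}

\begin{Lem}\label{hom}
Let $L'$ be split, and let $\psi\colon H^*(F_4(L);\Z)\to H^*(F_4(L');\Fp)$ be a homomorphism of graded rings. If $\psi(v_i)\equiv c_iv'_i$ modulo $J'$, with $c_i\ne0$ for $i=1,\dots,4$, then $L$ is split.
\end{Lem}

\begin{proof}
Let $\psi_0\colon P\to P'$ be the isomorphism $v_i\mapsto c_iv'_i$. An integral class whose reduction is zero is divisible by $p$, so it is killed by $\psi$. Hence $\psi$ respects every relation between integral classes which holds modulo $p$.

By \eqref{p1}, the products of $\psi(a_{ijk})$ with $\psi_0(v_i-v_j)$ and $\psi_0(v_i-v_k)$ lie in $J'$. By duality in $P'$, these two elements kill $\overline{\psi(a_{ijk})}$. So Lemma~\ref{alg} gives
\[
\overline{\psi(a_{ijk})}=f_{ijk}\,\psi_0(w_{ijk})
\]
for scalars $f_{ijk}\in\Fp$, alternating in the indices. The scalar $C=\langle\psi(U)\rangle=\langle\psi_0(U)\rangle$ is nonzero. By Lemmas \ref{alg} and \ref{mult},
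\begin{equation}\label{values}
\langle\psi(a_{ijk}u_iu_l)\rangle=Cf_{ijk},\qquad
\langle\psi(a_{ijk}a_{ijl})\rangle=Cm\,f_{ijk}f_{ijl}.
\end{equation}

On the six cyclic orders one checks the identities
\begin{gather*}
\eps_{234}=\eps_{123}+\eps_{134}+\eps_{142},\qquad
\eps_{123}\eps_{124}=\eps_{341}\eps_{342},\\
\eps_{123}\eps_{124}+\eps_{132}\eps_{134}+\eps_{142}\eps_{143}=1.
\end{gather*}
By \eqref{p2} and \eqref{p3} they give the following relations modulo $p$:
\begin{gather*}
a_{234}u_2u_1=a_{123}u_1u_4+a_{134}u_1u_2+a_{142}u_1u_3,\qquad
a_{123}a_{124}=a_{341}a_{342},\\
a_{123}a_{124}+a_{132}a_{134}+a_{142}a_{143}=\lambda U.
\end{gather*}
Put $X=f_{123}$, $Y=f_{134}$ and $Z=f_{142}$. Applying \eqref{values} to the three relations we get
\[
f_{234}=X+Y+Z,\qquad -XZ=Yf_{234},\qquad -m(XY+YZ+ZX)=\lambda .
\]
The first two equations give $Y^2=-(XY+YZ+ZX)$. Hence $\lambda=mY^2$.
\end{proof}

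An isomorphism as in the theorem, composed with reduction modulo $p$, gives a homomorphism $\psi\colon H^*(F_4(L);\Z)\to H^*(F_4(L');\Fp)$. By Proposition~\ref{low} we have $\psi(v_i)\equiv\sum_jc_{ij}v'_j$ modulo the ideal generated by the $x'_j$, for an invertible matrix $(c_{ij})$. Since $v_i^m=0$, Proposition~\ref{indep} shows that $(\sum_jc_{ij}v'_j)^m=0$ in $P'$. For $j\ne k$ the coefficient of $(v'_j)^{m-1}v'_k$ in this power is $mc_{ij}^{m-1}c_{ik}$. As $p\nmid m$, each row of the matrix has only one nonzero entry. After permuting the points of $F_4(L')$ the matrix is diagonal, and Lemma~\ref{hom} completes the proof.
\end{proof}

\section{Generalizations}

As in \cite{LS}, we pass to more points by placing the additional ones close to a given one.

\begin{Thm}\label{alln}
Theorem~\ref{main} holds with $F_n$ in place of $F_4$, for every $n\ge4$.
\end{Thm}

\begin{proof}
Suppose that $L'$ is split. For an injection $\alpha\colon\{1,\dots,4\}\to\{1,\dots,n\}$ define $s_\alpha\colon F_4(L')\to F_n(L')$ as follows. Put $y_i$ in position $\alpha(i)$. Fill the other positions with the images of $y_3$ under the circle action of $L'$ at times $t,2t,\dots,(n-4)t$, where $t>0$ is a sufficiently small continuous function on $F_4(L')$. Then $s_\alpha^*$ sends $v'_{\alpha(i)}$ to $v'_i$ and every other $v'_j$ to $v'_3$, and similarly for the $x'_j$.

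A ring isomorphism gives a homomorphism $\phi\colon H^*(F_n(L);\Z)\to H^*(F_n(L');\Fp)$. By Proposition~\ref{low}, $\phi(v_i)\equiv\sum_jc_{ij}v'_j$ modulo the $x'_j$, for an invertible matrix $(c_{ij})$. Given $j\ne k$, choose $\alpha$ with $\alpha(1)=j$ and $\alpha(2)=k$. Applying $s_\alpha^*\phi$ to $v_i^m=0$ gives $mc_{ij}^{m-1}c_{ik}=0$, as before. So there is a permutation $\pi$ with $\phi(v_i)\equiv c_iv'_{\pi(i)}$ and $c_i\ne0$.

Now let $\alpha$ be the restriction of $\pi$ to $\{1,\dots,4\}$. The pullback along the projection $F_n(L)\to F_4(L)$, followed by $s_\alpha^*\phi$, satisfies the hypothesis of Lemma~\ref{hom}. So $L$ is split.
\end{proof}

\begin{Cor}
In every odd dimension $d\ge3$ there are infinitely many pairs of homotopy equivalent closed smooth manifolds $M,M'$ with the following property. For some prime $p$ and all $n\ge4$, the spaces $F_n(M)$ and $F_n(M')$ have non-isomorphic cohomology rings over $\Z$ and over $\Fp$.
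\end{Cor}

\begin{proof}
Two lens spaces with the same $p$ and $m$ are homotopy equivalent if the products of their weights agree modulo $p$ \cite[\S29]{C}. The space $M'=L(p;1,\dots,1)$ is split.

For $m\ne4$ let $M$ have weights $(2,\frac12,1,\dots,1)$ modulo $p$. Then $\lambda/m$ equals $m(4m+9)$ up to a nonzero square. This integer lies strictly between $(2m+1)^2$ and $(2m+3)^2$ and differs from $(2m+2)^2$, so it is not a perfect square. For $m=4$ the weights $(4,\frac12,\frac12,1)$ lead in the same way to the integer $145$. An integer which is not a perfect square is a quadratic non-residue for infinitely many primes $p$. Theorem~\ref{alln} applies to all large ones.
\end{proof}

The number $\lambda$ is, up to a factor $24$, the coefficient of $t^2$ in the logarithm of
\[
\prod_j\frac{e^{t/2r_j}-e^{-t/2r_j}}{t/r_j},
\]
a symmetrized form of the Reidemeister torsion of $L$. One may ask whether cup products with more points detect the higher coefficients. Our argument does not decide the case of three points, nor that of even-dimensional manifolds or unordered configurations.

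\end{document}
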